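# Gradient blowup forces discontinuities in all entropy solutions of multidimensional conservation laws

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider systems of conservation laws with a convex entropy, in any number $n$ of spatial dimensions, whose fastest characteristic speed is simple and genuinely nonlinear. The known theorems on multidimensional shock formation follow a smooth solution up to a gradient singularity, where it is still continuous. We prove that if this singularity has finite order, then *every* bounded entropy solution that continues the smooth one is discontinuous. We assume no symmetry, no BV bound and no piecewise smoothness. Within time $t$ of a generic first singularity, there is a jump of size at least $c\sqrt t$, and this rate is sharp. We also show that the singular boundary of the classical development is a barrier: for isentropic gas dynamics, no bounded entropy solution extends across it. Finally, we prove that the formation of discontinuities is stable in $H^s$ for integers $s>n/2+1$, among solutions with values near a constant state, and that compressive acceleration waves become discontinuous by the time that their amplitude equation predicts. The two main ingredients are **i)** a Lax–Oleinik inequality for arbitrary entropy solutions of multidimensional systems and **ii)** a bound for the speed of propagation in terms of the size of the jumps.

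## 1. Introduction

A shock wave is a discontinuity. In more than one spatial dimension, however, the theorems on shock formation establish a different phenomenon: characteristics focus and the gradient becomes infinite. At that instant the solution is still continuous, typically of class $C^{1/3}$. The passage from this singularity to a jump has been made, in certain cases, by constructing one piecewise smooth continuation. Such a construction says nothing about other continuations.

The distinction matters. BV estimates fail in several dimensions [Ra], and there is no general theory of weak solutions. Entropy solutions of the compressible Euler equations need not be unique [DS, CDK], and they need not be unique even when they are Hölder continuous [GK]. One can therefore ask whether the shock can be avoided. Could a breaking wave be continued as a continuous, perhaps turbulent, entropy solution?

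We show that it cannot. A more detailed summary is Theorem 1.4, and the complete statements are in Sect. 7.

**Theorem 1.1 (Formation of discontinuities; very rough version).** *Consider a system of conservation laws with a convex entropy, in any number of spatial dimensions. Suppose that a smooth solution becomes singular at a point $p$ because its fastest characteristics, assumed simple and genuinely nonlinear, focus there to finite order. Then every bounded entropy solution that continues it has discontinuities in every neighborhood of $p$.*

**Remark 1.2 (The systems covered).** The hypotheses concern only one eigenvalue at one state and in one direction. They hold for the sound waves of compressible flow, classical or relativistic and with vorticity and entropy, under the usual thermodynamic assumptions. The slowest family is covered as well, by reflection. As in Speck's work [Sp] on transport equations coupled to symmetric hyperbolic systems, the singular family outruns all others. Unlike [Sp], we need conservation form, so that weak solutions make sense.

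**Remark 1.3 (What is not proved).** We do not construct entropy solutions, and we do not prove that they are unique. We do not show that the discontinuities fill a hypersurface. Intermediate characteristic families are not covered, since the region ahead of such a wave is influenced by its singularity.

### 1.1. Paper outline

- In Sect. 2, we define the systems, the solutions and the singularities.
- In Sect. 3, we bound the speed of propagation in terms of the jumps.
- In Sect. 4, we prove the Lax–Oleinik inequality.
- In Sect. 5, we combine these into a quantitative criterion for discontinuity.
- In Sect. 6, we analyze a classical solution just before its first singularity.
- In Sect. 7, we state and prove the main theorems.

### 1.2. A more precise statement of the main results

**Theorem 1.4 (Formation of discontinuities; rough version).** *For the systems of Theorem 1.1, the following hold.*

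1. **(The first singularity.)** *Within time $t$ of a preshock of order $k$, every bounded entropy solution has a jump of size at least $ct^{1/(2k)}$. The generic case is $k=1$.*
2. **(The singular boundary.)** *An entropy solution that extends a classical solution across a fold point of its singular boundary has a jump there whose size is bounded below by a constant of the system. For isentropic gas dynamics, no such extension exists.*
3. **(Stability.)** *For all data that are $H^s$-close to a small simple plane wave, every entropy solution with values in a fixed neighborhood of the background state becomes discontinuous near the breaking time of that wave.*
4. **(Acceleration waves.)** *If the amplitude equation of a compressive acceleration wave blows up before time $T$, then every bounded entropy solution is discontinuous before time $T$. The background is an arbitrary smooth solution.*

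Items 1 and 2 apply to any solution with the local structure described in Subsect. 2.4. Items 3 and 4 involve assumptions on the data alone, given the background solution.

### 1.3. The main ideas behind the proof

The proof sets two facts against each other.

First, an entropy solution can invade a classical one faster than the characteristic speed only by means of a jump, and the excess speed is bounded by a multiple of that jump. Thus a solution with small jumps remains classical ahead of a suitable characteristic surface, even after a singularity has formed behind that surface.

Second, a characteristic cannot survive if too much mass is pushing it from behind. For Burgers' equation, suppose that the solution equals $\lambda_0$ along a characteristic for a time $T$. By the Lax–Oleinik formula, the mean of $U_0-\lambda_0$ over an interval of length $d$ behind its foot is at most $d/(2T)$.

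We prove the second fact for systems, with the same constant to leading order. The difficulty is that nothing is known about the solution behind the front. Waves of the other families and transversal oscillations contribute to the flux with either sign. We therefore subtract a multiple of the relative entropy from the amplitude of the fastest wave. All other waves carry entropy backward relative to the front, so the modified flux is positive definite. Its coerciveness then absorbs the errors caused by localizing in the transversal directions.

No derivative of the entropy solution is ever estimated.

### 1.4. Connections to prior work

#### 1.4.1. Results in one spatial dimension

The scalar inequality above goes back to Lax [La] and Oleinik. Dafermos [D2] showed that continuous solutions of scalar balance laws obey the classical characteristic equations, which rules out continuous continuations in that setting. For systems, gradient blowup is due to Lax and John [Jo]. See [ACG] for its fine structure and [DY] for the construction of the ensuing shock.

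#### 1.4.2. Results in more than one spatial dimension

Sideris [S1, S2] proved the breakdown of classical solutions by playing an averaged conservation law with convex flux against finite speed of propagation. Our strategy descends from his. He has recently studied lifespan bounds and faster-than-classical propagation for weak solutions of the three-dimensional Euler equations [S3]. That is the closest antecedent of Sect. 3, and we claim no priority for the principle that such propagation signals a discontinuity. Our results concern general systems, and singularities that may lie in the interior of the disturbance.

Constructive descriptions of gradient blowup are due to Alinhac [Al] and Christodoulou [C1]. They were extended to coupled systems by Speck [Sp], and to flows with vorticity and entropy in [BSV, LS]. Klainerman, Wang, Yang and Yu [KWYY] proved that such blowup is inevitable for small irrotational data. The singular boundary of the classical development is described in [C1, AS, SV, ASY]. Piecewise smooth continuations are constructed in [C2] for a restricted problem, and in [BDSV] under symmetry. These works motivate the definitions of Subsect. 2.4, but our proofs do not use them.

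The amplitude equation for acceleration waves is classical [VC]. The expectation that its blowup produces a shock is usually attributed to Coleman and Gurtin [CG].

We use the relative entropy method of Dafermos and DiPerna [D1, Di]; see [Wi] for a localized version. Combinations of a linear functional with the entropy also occur in the theory of $a$-contraction for extremal shocks [LV, GKV]. The uniform estimate in Lemma 5.1 is of the type introduced in [KM].

### 1.5. Notation and conventions for constants

We write $x=(x^1,y)$ with $y=(x^2,\dots,x^n)$. The index $j$ runs over $1,\dots,n$, the index $i$ runs over $2,\dots,n$, and repeated indices are summed. We fix an integer $s>n/2+1$. Constants $C,c>0$ may change from line to line. They may depend on the system and on a compact convex set containing the values of the solutions under consideration.

## 2. Setup of the problem and fundamental definitions

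### 2.1. The equations

We study

$$\partial_tU+\partial_jf^j(U)=0,\tag{2.1}$$

where the $f^j$ are smooth on an open convex set $\mathcal O\subset\mathbb R^m$. We set $A^j=Df^j$. We assume that there are smooth functions $\eta,q^j$ with

$$Dq^j=D\eta\,A^j,\qquad S:=D^2\eta>0 .$$

Then the matrices $SA^j$ are symmetric.

Let $\lambda(U,\xi)$ be the largest eigenvalue of $\xi_jA^j(U)$. It is a maximum of Rayleigh quotients, so it is subadditive and positively homogeneous in $\xi$. We call $(U,\xi)$ **genuinely nonlinear** if this eigenvalue is simple and its right and left eigenvectors can be normalized by

$$D_U\lambda\cdot r=1,\qquad \ell r=1 .$$

In that case, $\ell\,\xi_jD^2f^j(r,r)=1$, and the ray velocity is $g^j:=\ell A^jr=\partial\lambda/\partial\xi_j$. When $\xi$ is omitted, it equals $e_1$.

We fix a state $U_*$ such that $(U_*,e_1)$ is genuinely nonlinear, and we set $\lambda_*=\lambda(U_*)$. We denote by $\mathcal R$ the integral curve of $r$ through $U_*$, parametrized so that $\lambda(\mathcal R(\Lambda))=\Lambda$. If $\Lambda(t,x^1)$ solves Burgers' equation, then $\mathcal R(\Lambda)$ solves (2.1). These solutions are the simple plane waves.

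The class of systems is invariant under Galilean changes of coordinates, which subtract constant multiples of $U$ from the fluxes.

### 2.2. Entropy solutions and their jumps

An **entropy solution** is a measurable function, with values in a compact subset of $\mathcal O$, that satisfies (2.1) and

$$\partial_t\eta(U)+\partial_jq^j(U)\le0$$

in the sense of distributions. When data $U_0$ are prescribed, both weak formulations include the initial terms $U_0$ and $\eta(U_0)$.

The **jump** of $U$ at a spacetime point $p$ is

$$\operatorname{osc}U(p):=\lim_{\delta\downarrow0}\ \operatorname*{ess\,sup}_{p',p''\in B_\delta(p)}|U(p')-U(p'')| .$$

This function is upper semicontinuous. It vanishes on an open set exactly when $U$ has a continuous representative there.

### 2.3. Relative quantities

For states $U,V$, we put $W=U-V$ and

$$\begin{aligned}
f^j(U|V)&=f^j(U)-f^j(V)-A^j(V)W,\\
e&=\eta(U)-\eta(V)-D\eta(V)W,\\
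Q^j&=q^j(U)-q^j(V)-D\eta(V)\big(f^j(U)-f^j(V)\big).
\end{aligned}$$

Taylor's formula gives

$$e=\tfrac12W^TSW+O(|W|^3),\qquad Q^j=\tfrac12W^TSA^jW+O(|W|^3).\tag{2.2}$$

Hence $e\approx|W|^2$ and $|Q|\le Ce$ on compact sets. Moreover, there is a constant $C_1$ such that

$$\xi\cdot Q\le\big(\lambda(V,\xi)+C_1|\xi||W|\big)\,e .\tag{2.3}$$

If $U$ is an entropy solution and $V$ is a $C^1$ solution, then the relative entropy inequality [D1, Chapter 5] states that

$$\partial_te+\operatorname{div}Q\le C|\nabla V|\,e ,\tag{2.4}$$

with the corresponding initial term. In particular, if $U=V$ initially on a ball, then $U=V$ in a cone over that ball.

### 2.4. Geometric singularities

We describe a classical solution near the origin by functions $\varphi,\mathcal V$ of geometric coordinates $(t,u,y)$. We set

$$\Upsilon=(t,\varphi,y),\qquad\mathcal V=U\circ\Upsilon,\qquad\mu=\partial_u\varphi,\qquad\xi=e_1-\nabla_y\varphi .$$

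Here $\mu$ is the inverse foliation density of the level sets of $u$. Where $\mu>0$, we require these level sets to be characteristic for the fastest speed, and we require (2.1):

$$\partial_t\varphi=\lambda(\mathcal V,\xi),\qquad
\mu\,(\partial_t\mathcal V+A^i\partial_i\mathcal V)+(\xi_jA^j-\partial_t\varphi)\,\partial_u\mathcal V=0 .\tag{2.5}$$

We choose Cartesian coordinates so that $\varphi(0)=0$ and $\nabla_y\varphi(0)=0$, and we assume that $\mathcal V(0)=U_*$.

The characteristics focus at the origin if $\mu(0)=0$ and $L\mu(0)<0$, where $L=\partial_t+g^i\partial_i$. By (2.5), we have $L\mu=D_U\lambda\cdot\partial_u\mathcal V$, and $\partial_u\mathcal V(0)$ is parallel to $r$. After rescaling $u$, we may therefore assume that

$$\mu(0)=0,\qquad L\mu(0)=-1,\qquad\partial_u\mathcal V(0)=-r(U_*).\tag{2.6}$$

**Definition 2.1 (Preshock).** The origin is a *preshock of order $k\ge1$* if $\varphi,\mathcal V$ are smooth on $\{t\le0\}$ near the origin, $\mu>0$ for $t<0$, (2.5)–(2.6) hold, and for some $b_0>0$,

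$$\mu(0,u,0)=(2k+1)b_0u^{2k}+O(|u|^{2k+1}).$$

Since $\mu\ge0$, any finite order of vanishing is even, and $\nabla_y\mu(0)=0$. The case $k=1$ is the transversal convexity condition of [AS].

**Definition 2.2 (Fold point).** The origin is a *fold point* if $\varphi\in C^2$ and $\mathcal V\in C^1$ near the origin, (2.5) holds where $\mu>0$, (2.6) holds, and $\partial_u\mu(0)>0$.

At a fold point, the classical solution is defined on $\Upsilon(\{\mu>0\})$, and $\Upsilon(\{\mu=0\})$ is its singular boundary.

## 3. Jumps and the speed of propagation

In this section, $U$ is an entropy solution and $V$ is a $C^1$ solution.

**Lemma 3.1 (Supersonic contact requires a jump).** *Let $\Gamma$ be a $C^1$ function near a point $p$ in the interior of the domain. Suppose that $U=V$ a.e. on $\{\Gamma<\Gamma(p)\}$ near $p$, and that at $p$,*

$$\partial_t\Gamma>\lambda(V,-\nabla\Gamma)+C_1|\nabla\Gamma|\operatorname{osc}U .\tag{3.1}$$

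*Then $U=V$ a.e. near $p$.*

*Proof.* By (3.1), $d\Gamma(p)\ne0$. So every ball about $p$ contains a set of positive measure on which $U=V$. It follows that $|W|\le\operatorname{osc}U(p)+o(1)$ a.e. near $p$.

Put $\hat\Gamma(p')=\Gamma(p')-\Gamma(p)+|p'-p|^2$. By (2.3) and (3.1),

$$e\,\partial_t\hat\Gamma+Q\cdot\nabla\hat\Gamma\ge ce\qquad\text{a.e. near }p .$$

On the support of $e$, the set $\{\hat\Gamma<\delta\}$ lies within distance $\sqrt\delta$ of $p$. For small $\delta$, we may therefore test (2.4) with $\exp(-Ct)(\delta-\hat\Gamma)_+$. This yields

$$\iint_{\{\hat\Gamma<\delta\}}\exp(-Ct)\,\big(e\,\partial_t\hat\Gamma+Q\cdot\nabla\hat\Gamma\big)\le0 .$$

Hence $e=0$ on $\{\hat\Gamma<\delta\}$, which is a neighborhood of $p$. ∎

**Proposition 3.2 (Domains of determinacy).** *Let $\Gamma\in C^1([0,T]\times\mathbb R^n)$. Suppose that $\{\Gamma\le0\}$ is compact, and that $U$ and $V$ are defined near it for $0\le t<T$. Assume that $U_0=V(0)$ a.e. on $\{\Gamma(0,\cdot)<0\}$, and that*

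$$\partial_t\Gamma\ge\lambda(V,-\nabla\Gamma)+C_1|\nabla\Gamma|\operatorname{osc}U\qquad\text{on }\{\Gamma<0,\ 0<t<T\}.\tag{3.2}$$

*Then $U=V$ a.e. on $\{\Gamma<0\}$.*

*Proof.* Let $\mathcal K$ be the support of $U-V$ in $\{0\le t<T\}$, and suppose that it meets $\{\Gamma<0\}$. For small $\delta>0$, the function $\Gamma+\delta/(T-t)$ attains a negative minimum over $\mathcal K$ at some point $p$ with $t<T$. Uniqueness in cones shows that $p$ is not on $\{t=0\}$. Lemma 3.1 applies to this function at $p$ and gives $p\notin\mathcal K$, a contradiction. ∎

To achieve compactness, we will add to $\Gamma$ the function

$$P_R=(|x|+C_0t-R)_+^2,\qquad R>C_0T .\tag{3.3}$$

It satisfies $\partial_tP_R=C_0|\nabla P_R|$. We fix $C_0$ larger than $|\lambda(V,\xi)|+C_1\operatorname{osc}U$ for all unit vectors $\xi$. By the subadditivity of $\lambda$, adding $P_R$ then preserves the inequality in (3.2).

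## 4. A Lax–Oleinik inequality for systems

### 4.1. A current with a positive flux

Let $(V,\xi)$ be genuinely nonlinear, let $\ell=\ell(V,\xi)$, and let $K>0$. We define

$$\sigma=\ell W-Ke,\qquad F^j=\ell\big(f^j(U)-f^j(V)\big)-KQ^j .$$

If $V$ and $\xi$ are constant, then every entropy solution satisfies

$$\partial_t\sigma+\partial_jF^j\ge0 .\tag{4.1}$$

The flux of this current through a plane that moves at the characteristic speed is

$$N:=\xi_jF^j-\lambda(V,\xi)\,\sigma=\ell\,\xi_jf^j(U|V)+K\big(\lambda(V,\xi)\,e-\xi\cdot Q\big).\tag{4.2}$$

We write $W'=W-(\ell W)r$.

**Lemma 4.1 (Coerciveness).** *Let $(V,\xi)$ range over a compact set of genuinely nonlinear pairs. There is $c>0$ with the following property. If $0<\epsilon<1$, if $K$ is large depending on $\epsilon$, and if $|W|$ is small depending on $\epsilon$ and $K$, then*

$$N\ge\tfrac{1-\epsilon}2(\ell W)^2+cK|W'|^2 .\tag{4.3}$$

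*Moreover, for each fixed $K$,*

$$N=\tfrac12(\ell W)^2+O\big(|W'||W|+|W|^3\big).\tag{4.4}$$

*Proof.* The first term on the right of (4.2) equals $\frac12(\ell W)^2+O(|W'||W|+|W|^3)$. By (2.2), the second equals

$$\tfrac K2W^TS(\lambda-\xi_jA^j)W+O(K|W|^3).$$

Since $\lambda$ is the largest eigenvalue and is simple, this quadratic form is nonnegative and has kernel $\mathbb Rr$. It is therefore comparable to $K|W'|^2$. Both claims follow, the first by Young's inequality. ∎

**Definition 4.2.** A compact neighborhood $\mathcal U\subset\mathcal O$ of $U_*$ is *coercive* if there are $K,c>0$ such that $N\ge c|U-V|^2$ for all $U\in\mathcal U$ and all $(V,\xi)$ near $(U_*,e_1)$.

By Lemma 4.1, there is $\delta_0>0$, depending only on the system and on $U_*$, such that **the closed ball of radius $\delta_0$ about $U_*$ is coercive**. For isentropic gases, no smallness is needed.

**Lemma 4.3 (Isentropic gas dynamics).** *Consider the isentropic Euler equations with pressure $\Pi(\rho)$, where $\Pi'>0$ and $\Pi''>0$, and take the energy as the entropy. Then every compact neighborhood of $U_*$ in $\{\rho>0\}$ is coercive.*

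*Proof.* By rotation and homogeneity, we may take $\xi=e_1$. Write $U=(\rho,\rho v)$ and $V=(\bar\rho,\bar\rho\bar v)$, let $\bar c$ be the sound speed of $V$, and put $Z=|v^1-\bar v^1|^2+|\rho-\bar\rho|^2$.

The covector $\ell$ involves only $\rho$ and $\rho v^1$, and the mass flux is linear. Thus $\ell f^1(U|V)$ is a positive multiple of

$$\rho(v^1-\bar v^1)^2+\Pi(\rho)-\Pi(\bar\rho)-\Pi'(\bar\rho)(\rho-\bar\rho),$$

which is at least $cZ$. A direct computation gives

$$\lambda e-Q^1=\big(\bar c-(v^1-\bar v^1)\big)e-(v^1-\bar v^1)\big(\Pi(\rho)-\Pi(\bar\rho)\big)\ge\tfrac{\bar c}2e-CZ .$$

For small $K>0$, we conclude that $N\ge\frac12K\bar c\,e$. ∎

We also need a version of (4.1) adapted to curved surfaces. Let $X(t,y)\in C^2$ and $V(t,y)\in C^1$, and take $\xi=e_1-\nabla_yX$. Define

$$E_1=\lambda(V,\xi)-\partial_tX,\qquad E_2=\ell\big(\partial_tV+A^i(V)\partial_iV\big).$$

In the coordinates $(t,z,y)$ with $z=x^1-X$, we claim that

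$$\partial_t\sigma+\partial_z(N+E_1\sigma)+\partial_iF^i\ge-E_2-C\big(|\partial V|+|\partial\xi|\big)|W| .\tag{4.5}$$

Indeed, $\sigma$ and $F^j$ are affine in $(U,\eta(U))$ and $(f^j(U),q^j(U))$, with coefficients that are smooth in $(V,\xi)$. The product rule adds to (4.1) the terms in which these coefficients are differentiated. At $U=V$, those terms sum to $-E_2$, and they are Lipschitz in $U$. The change of variables has Jacobian one, which proves (4.5).

### 4.2. The inequality

For $0<\epsilon<1/4$, let $h$ be the continuous piecewise linear function with

$$h=0\ \text{ on }(-\infty,0],\qquad h'=1/\epsilon\ \text{ on }(0,\epsilon),\qquad h'=\epsilon\ \text{ on }(\epsilon,\infty).\tag{4.6}$$

The small positive slope is what lets us use the coerciveness of $N$ throughout the region of integration.

In the next lemma, $z=0$ is a surface behind the front, and the front is at $z=1-t$.

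**Lemma 4.4 (Lax–Oleinik inequality).** *Let $\sigma,N,G$ and $w\ge0$ be bounded measurable functions on $\{0<t<1,\ 0<z<2,\ |y|<1/\epsilon\}$. Suppose that for some constant $C_2$:*

1. *$\partial_t\sigma+\partial_zN+\operatorname{div}_yG\ge-\epsilon(1+w)$ weakly, with initial value $\sigma_0$ on $\{0<z<1+2\epsilon\}$, and $|\sigma_0|\le C_2$;*
2. *$N\ge w^2/C_2-\epsilon$ and $|G|\le C_2w$;*
3. *$|\sigma+1|+|N-\frac12|\le C_2\epsilon$ on the strip $\{\epsilon<z-1+t<2\epsilon\}$.*

*Then, with $C$ depending only on $C_2$ and $n$,*

$$\operatorname*{ess\,inf}_y\int_0^1\sigma_0\,dz\le-\tfrac12+C\epsilon .\tag{4.7}$$

*Proof.* Let $\chi$ equal $1$ on $(-\infty,\epsilon]$, equal $0$ on $[2\epsilon,\infty)$, and be linear in between. Let $\beta(y)$ be the square of a rescaled bump function supported in $\{|y|<1/\epsilon\}$, with

$$\int\beta\,dy=1,\qquad\int|\nabla\beta|^2/\beta\,dy\le C\epsilon^2 .$$

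We use the test function $\zeta=h(z-2\epsilon)\,\chi(z-1+t)\,\beta(y)$, which vanishes at $t=1$. Hypothesis 1 gives $I_1+I_2+I_3\le0$, where

$$\begin{aligned}
I_1&=\int\zeta\sigma_0\,dz\,dy,\\
I_2&=\iint h\chi'\beta\,(\sigma+N),\\
I_3&=\iint\chi\,\big[h'\beta N+h\nabla\beta\cdot G-\epsilon h\beta(1+w)\big].
\end{aligned}$$

At $t=0$, we have $h\chi=1+O(\epsilon)$ for $3\epsilon\le z\le1$. So $I_1$ is at least the left side of (4.7) minus $C\epsilon$.

Next, $\iint h\chi'\beta=-1+O(\epsilon)$, so hypothesis 3 gives $I_2=\frac12+O(\epsilon)$.

On the support of $\zeta$, we have $h\le2$ and $h'\ge\epsilon$, and $\iint\chi h'\beta\le C$. Hypothesis 2 and Young's inequality give

$$I_3\ge-C\epsilon-\frac C\epsilon\int\Big(\frac{|\nabla\beta|^2}\beta+\epsilon^2\beta\Big)dy\ge-C\epsilon .$$

Adding the three bounds proves (4.7). ∎

## 5. A criterion for discontinuity

In this section, $\mathcal U$ is a coercive set. We consider a wave of amplitude $a$ and width $aT$, observed for a time $T$. In a frame that moves with speed $\lambda_0$, the natural variables are

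$$\hat t=\frac tT,\qquad\hat x=\frac{x^1-\lambda_0t}{aT},\qquad\hat y=\frac yT .\tag{5.1}$$

All Sobolev norms in this section are taken in $(\hat x,\hat y)$. Given $\kappa\in(0,1)$, we consider smooth profiles $\psi(\hat x)$ with

$$\psi(0)=0,\qquad\psi'\ge-1+\kappa,\qquad\|\psi'\|_{C^s(\mathbb R)}\le\frac1\kappa,\qquad|\lambda_0-\lambda_*|+a+a\|\psi\|_{L^\infty}\le a_0,\tag{5.2}$$

where $a_0$ is small. The solution $\Psi(\hat t,\hat x)$ of Burgers' equation with data $\psi$ is smooth for $0\le\hat t\le1$, and $\|\partial_{\hat x}\Psi\|_{C^s}\le C$. Here and below, constants may depend on $\kappa$. We denote the corresponding simple wave by

$$\bar V=\mathcal R(\lambda_0+a\Psi).$$

**Lemma 5.1 (Uniform stability before breaking).** *There are $\theta_0$ and $C$, independent of $a$ and $T$, with the following property. If $\|w_0\|_{H^s(\mathbb R^n)}\le\theta\le\theta_0$, then (2.1) has a $C^1$ solution $V=\bar V+aw$ on $[0,T]\times\mathbb R^n$, with $w|_{t=0}=w_0$ and $\|w\|_{H^s}\le C\theta$.*

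*Proof.* We pass to the moving frame, so that $\lambda_0=0$, and we drop the hats. Put $B=a^{-1}\big(A^1(V)-A^1(\bar V)\big)$. The equation for $w$ is

$$\partial_tw+a^{-1}A^1(V)\partial_xw+A^i(V)\partial_iw=-B\,r(\bar V)\,\partial_x\Psi .$$

Suppose that $\|w\|_{H^s}\le1$. Then $|\nabla V|\le Ca$, and the equation gives $|\partial_tV|\le C$. Thus $\partial_tS(V)$, $a^{-1}\partial_x(SA^1)(V)$ and $\partial_i(SA^i)(V)$ are bounded uniformly in $a$.

Moser's estimates give $\|B\|_{H^s}\le C\|w\|_{H^s}$. We have $a^{-1}A^1(V)=a^{-1}A^1(\bar V)+B$, and the gradient of $a^{-1}A^1(\bar V)$ is bounded in $C^{s-1}$. Hence, for $|I|\le s$,

$$\big\|[\partial^I,a^{-1}A^1(V)]\,\partial_xw\big\|_{L^2}\le C\|w\|_{H^s}.$$

The other commutators, and the $H^s$ norm of the right side, obey the same bound. The energy $E=\sum_{|I|\le s}\int(\partial^Iw)^TS(V)\,\partial^Iw$ therefore satisfies $E'\le CE$. The lemma follows from Gronwall's inequality and the standard local existence and continuation theorems [Ma, Chapter 2]. ∎

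**Proposition 5.2 (Quantitative criterion).** *For each $\kappa\in(0,1)$, there are $M,\theta,a_0>0$ such that the following holds. Assume (5.2) and put $V_0=\mathcal R(\lambda_0)$. Let $U$ be an entropy solution on $[0,T)\times(-MT,MT)^n$ with values in $\mathcal U$. Suppose that its data satisfy two conditions.*

- **Ahead of the front.** *On the box $\Omega=(0,M/a)\times(-M,M)^{n-1}$,*

$$\big\|a^{-1}\big(U_0-\bar V(0)\big)\big\|_{H^s(\Omega)}\le\theta .\tag{5.3}$$

- **Behind the front.** *For $-1<\hat x<0$ and $\hat y\in(-M,M)^{n-1}$,*

$$|U_0-V_0|\le\frac a\kappa,\qquad\frac1a\int_{-1}^0\ell(V_0)(U_0-V_0)\,d\hat x\ge\frac12+\kappa .\tag{5.4}$$

*Then*

$$\frac1T\int_0^T\ \sup_{x\in(-MT,MT)^n}\operatorname{osc}U(t,x)\,dt\ge\theta a .\tag{5.5}$$

No regularity is assumed behind the front. The threshold $\frac12$ is the same as for Burgers' equation.

*Proof.* By scaling and a Galilean change, we take $T=1$ and $\lambda_0=0$. The latter displaces the spatial domain by a bounded amount, which we absorb into $M$. We choose constants in the following order: $\epsilon$ small depending on $\kappa$, then $M$ large, then $\theta$ and $a_0\le\epsilon$ small. The constants $C$ below do not depend on $\epsilon$, $M$, $\theta$ or $a$. Suppose that (5.5) fails.

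*Step 1: A classical comparison solution.* A box whose sides have length at least one has an $H^s$ extension operator with uniformly bounded norm. We extend the function in (5.3) to $\mathbb R^n$ and apply Lemma 5.1. We obtain a $C^1$ solution $V$ with

$$V(0)=U_0\ \text{ on }\Omega,\qquad|V-\bar V|\le C\theta a .$$

*Step 2: The solution stays classical ahead of the front.* Let $\upsilon(t,x^1)$ be the foot of the characteristic of $\bar V$ through $(t,x^1)$. Then

$$\partial_t\upsilon+\lambda(\bar V)\,\partial_1\upsilon=0,\qquad C^{-1}\le\partial_1\upsilon\le C,\qquad\upsilon(t,0)=0 .$$

Let $R=C_0+2+1/\epsilon$. Since $P_R$ grows quadratically, the set $\{P_R\le\upsilon\}$ lies in $\{|x|\le M/2\}$ if $M$ is large.

The function $\max_{|x|\le M/2}\operatorname{osc}U(t,x)$ is bounded and upper semicontinuous in $t$. As (5.5) fails, it has a continuous majorant $J$ with $\int_0^1J\,dt\le2\theta a$. We define

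$$\gamma(t)=C\int_0^t(\theta a+J)\,dt',\qquad\Gamma=\gamma(t)-\upsilon+P_R .$$

We have $|\lambda(V)-\lambda(\bar V)|\le C\theta a$, so (3.2) holds if the constant in $\gamma$ is large. Also, $\{\Gamma(0,\cdot)<0\}\subset\Omega$. Proposition 3.2 gives $U=V$ on $\{\Gamma<0\}$.

Since $\gamma\le C\theta a$, this set contains the strip $\{\epsilon<\hat x<2\epsilon,\ |y|<1/\epsilon\}$ once $\theta$ is small compared with $\epsilon$. On that strip,

$$|U-V_0|\le|V-\bar V|+|\bar V-V_0|\le C\epsilon a .\tag{5.6}$$

*Step 3: The contradiction.* We form the current of Subsect. 4.1 with $\xi=e_1$ and the constant state $V_1=\mathcal R(a)$, whose speed is $a$. We put

$$z=\hat x+1-t,\qquad\hat\sigma=\frac\sigma a,\qquad\hat N=\frac N{a^2},\qquad G^i=\frac{F^i}a,\qquad w=\frac{|U-V_1|}a .$$

Then (4.1) becomes $\partial_t\hat\sigma+\partial_z\hat N+\partial_iG^i\ge0$. Hypothesis 2 of Lemma 4.4 holds because $\mathcal U$ is coercive.

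We have $V_0-V_1=-a\,r(V_1)+O(a^2)$. So (5.6) and (4.4) give $\hat\sigma=-1+O(\epsilon)$ and $\hat N=\frac12+O(\epsilon)$ on the strip, which is hypothesis 3.

Finally, (5.3) and (5.4) show that for $0<z<1+2\epsilon$, the initial value

$$\hat\sigma_0=a^{-1}\ell(V_0)(U_0-V_0)-1+O(a)$$

is bounded, and that $\int_0^1\hat\sigma_0\,dz\ge-\frac12+\kappa-Ca$. Lemma 4.4 now yields $\kappa\le C\epsilon$, which is false for small $\epsilon$. ∎

## 6. Estimates near a preshock

In this section, the origin is a preshock of order $k$. After a Galilean change, $\lambda_*=\partial_t\varphi(0)=0$. We work at time $t=-\tau$, where $\tau>0$ is small, and we set

$$\varsigma=(\tau/b_0)^{1/(2k)},\qquad a=\tfrac43\varsigma,\qquad T=3\tau,\qquad\Lambda(x^1)=\lambda\big(U(-\tau,x^1,0)\big).\tag{6.1}$$

On the line $y=0$, put $u=\varsigma\hat u$. Taylor's formula and (2.6) give, as $\tau\to0$ and locally uniformly in $\hat u$,

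$$\frac{\varphi}{\varsigma\tau}\to\hat u+\hat u^{2k+1},\qquad\frac\Lambda\varsigma\to-\hat u .\tag{6.2}$$

Moreover, as $\tau$ and $u$ tend to zero, with no restriction on $\hat u$,

$$T\,\partial_1\Lambda=\frac{T\,\partial_u\Lambda}\mu=-\frac{3+o(1)}{1+(2k+1)\hat u^{2k}} .\tag{6.3}$$

The next lemma shows that the solution is close to a simple wave in a ball of radius comparable to $\tau$. This is much larger than the width $aT$ of the steep layer, and we need all of it because the other waves cross it in time $T$.

**Lemma 6.1 (Approximation by a simple wave).** *Fix $C_*>0$. Let $D$ be any product, possibly empty, of the Cartesian operators $D_1=aT\partial_1$ and $D_i=T\partial_i$. As $\tau\to0$, uniformly for $|x|\le C_*\tau$,*

$$D\big(U-\mathcal R(\Lambda)\big)=o(a^{3/2}).\tag{6.4}$$

*Moreover, $|D_1^m\Lambda|\le C_ma$ for $m\ge1$, with $C_m$ independent of $C_*$.*

*Proof.* Let $\omega=(\tau+u^{2k})^{1/(2k)}$. For $|y|\le C_*\tau$ and small $|u|$ and $\tau$, we have $\mu\approx\omega^{2k}$. Since $\varphi(-\tau,0,y)=O(\tau^2)$, the condition $|x|\le C_*\tau$ implies that

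$$a\lesssim\omega\lesssim\tau^{1/(2k+1)} .\tag{6.5}$$

We say that a function belongs to $\mathcal S^d$ if its derivatives $\partial_u^m\partial_y^I$ in geometric coordinates are $O(\omega^{d-m-2k|I|})$, uniformly in $\tau$. Smooth functions belong to $\mathcal S^0$. By Definition 2.1, $\mu^{\pm1}\in\mathcal S^{\pm2k}$.

Since $\mu(0,u,y)\ge0$, Glaeser's inequality $|\nabla_y\mu|^2\le C\mu$ gives $\nabla_y\mu(0,u,0)=O(|u|^k)$. Integrating in $u$, we get $\nabla_y\varphi(0,u,0)=O(|u|^{k+1})$. Moving to time $-\tau$ and to $|y|\le C_*\tau$ changes each derivative by $O(\tau)=O(\omega^{2k})$. Hence $\nabla_y\varphi\in\mathcal S^{k+1}$.

In geometric coordinates,

$$D_1=\frac{aT}\mu\,\partial_u,\qquad D_i=T\Big(\partial_i-\frac{\partial_i\varphi}\mu\,\partial_u\Big).$$

Because $aT\lesssim\omega^{2k+1}$ and $T\lesssim\omega^{2k}$, these operators preserve each class $\mathcal S^d$.

We have $D_1\Lambda\in aT\,\mathcal S^{-2k}$, which proves the last claim. That estimate uses only the line $y=0$, so its constants do not depend on $C_*$.

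Next, $D_i\mathcal V\in\tau\,\mathcal S^{1-k}$. So $D_iU$ and all its $D$-derivatives are $O(\tau a^{1-k})=O(a^2)$. Integrating in $y$, we see that $U(x^1,y)-U(x^1,0)$ and all its $D$-derivatives are $O(a^2)$.

It remains to estimate $E=\mathcal V-\mathcal R(\Lambda)$ on $y=0$. By (2.5) and the bounds for $\mu$ and $\nabla_y\varphi$,

$$\big(A^1(\mathcal V)-\lambda(\mathcal V)\big)\partial_u\mathcal V\in\mathcal S^{k+1}.$$

The eigenvalue is simple, so $\partial_u\mathcal V-(\partial_u\Lambda)\,r(\mathcal V)\in\mathcal S^{k+1}$. As $\mathcal R'=r(\mathcal R)$, it follows that

$$\partial_uE=BE+H,$$

where $B$ has bounded derivatives of all orders and $H\in\mathcal S^{k+1}$. At $u=0$, we have $E=O(\tau)$. Gronwall's inequality and (6.5) give

$$E=O(\tau+\omega^{k+2})=O\big(\tau^{(k+2)/(2k+1)}\big).$$

This is $o(a^{3/2})$, because $\frac{k+2}{2k+1}>\frac3{4k}$ for all $k\ge1$.

We also have $E=O(\omega^{k+1})$. Differentiating the equation for $E$ repeatedly, we find that $\partial_uE\in\mathcal S^{k+1}$. Therefore $D_1E\in aT\,\mathcal S^{1-k}$, and $D_1^mE=O(a^3)$ for $m\ge1$. This proves (6.4). ∎

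## 7. The main theorems

### 7.1. The first singularity

**Theorem 7.1 (Every continuation past a preshock is discontinuous).** *Let $U$ be an entropy solution of (2.1) in a spacetime neighborhood of the origin. Suppose that for $t<0$, it is a classical solution with a preshock of order $k$ at the origin. Then at least one of the following holds.*

**I)** $\operatorname{osc}U(0)\ge\delta_0$.

**II)** *There are $c,C>0$ such that for all small $\tau>0$,*

$$\frac1\tau\int_0^\tau\ \sup_{|x|\le C\tau}\operatorname{osc}U(t,x)\,dt\ge c\,\tau^{1/(2k)} .\tag{7.1}$$

*If $U$ takes values in a coercive set near the origin, then **II)** holds. In particular, **II)** always holds for the gases of Lemma 4.3.*

The exponent is sharp. For Burgers' equation with $\varphi=-tu+u^{2k+1}$ and $\mathcal V=-u$, the entropy solution has a jump of size $2t^{1/(2k)}$.

*Proof.* If **I)** fails, then near the origin, $U$ takes values in the coercive ball of radius $\delta_0$. So it suffices to prove **II)** when the values lie in a coercive set.

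We apply Proposition 5.2, starting at time $-\tau$, with $a$ and $T$ as in (6.1). We place the front at $x_0=\varphi(-\tau,\varsigma,0)$, which corresponds to $\hat u=1$, and we put $\lambda_0=\Lambda(x_0)$ and $\hat x=(x^1-x_0)/(aT)$. By (6.2), on the line $y=0$,

$$\hat x=\tfrac14\big(\hat u+\hat u^{2k+1}-2\big)+o(1),\qquad\frac{\Lambda-\lambda_0}a=\tfrac34(1-\hat u)+o(1).\tag{7.2}$$

For $0\le\hat x\le M/a$, let $\psi=(\Lambda-\lambda_0)/a$. By (6.3), $\psi'\ge-\frac34-o(1)$ there, and $\psi'\ge-\frac78$ on a fixed small interval to the left of $0$. We extend $\psi$ to $\mathbb R$ by cutting off its derivative on that interval and on $[M/a,2M/a]$.

By Lemma 6.1 and (6.5), conditions (5.2) hold for small $\tau$, with some $\kappa\le\frac18$ that depends on neither $\tau$ nor $M$. This $\kappa$ determines $M$, $\theta$ and $a_0$.

The box $\Omega$ has volume $O(1/a)$ in the variables $(\hat x,\hat y)$. So by (6.4), the norm in (5.3) is

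$$a^{-1}\cdot o(a^{3/2})\cdot O(a^{-1/2})=o(1).$$

By (7.2), the interval $-1\le\hat x\le0$ corresponds in the limit to $-1\le\hat u\le1$. Since $d\hat x/d\hat u$ is even in the limit, (6.4) and (7.2) give

$$\frac1a\int_{-1}^0\ell(V_0)(U-V_0)\,d\hat x\to\frac34,$$

uniformly in $\hat y$. They also give $|U-V_0|\le2a$ on this interval. Thus (5.4) holds.

Proposition 5.2 now bounds the mean jump over the time interval $(-\tau,2\tau)$ from below by $\theta a$. There are no jumps for $t<0$. Replacing $2\tau$ by $\tau$, we obtain (7.1). ∎

### 7.2. The singular boundary

**Theorem 7.2 (Inextendibility across the singular boundary).** *Suppose that a classical solution has a fold point at the origin. Let $U$ be an entropy solution in a spacetime neighborhood of the origin that agrees with the classical solution on $\Upsilon(\{\mu>0\})$. Then there is no neighborhood of the origin on which $U$ takes its values in a coercive set. Consequently, $\operatorname{osc}U(0)\ge\delta_0$. For the gases of Lemma 4.3, no such $U$ exists.*

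Thus, for such gases, every entropy solution defined near a fold point must differ from the classical development somewhere before its singular boundary.

*Proof.* Suppose that $U$ takes values in a coercive set. After a Galilean change in $y$, we have $g^i(0)=0$, and hence $\partial_t\mu(0)=-1$. Put $b_0=\partial_u\mu(0)$ and $t'=t-y\cdot\nabla_y\mu(0)$. Then

$$\mu=-t'+b_0u+o(|t|+|u|+|y|).$$

We fix a small $\epsilon$ and let $\varsigma\downarrow0$. We set

$$a=\tfrac45\varsigma,\qquad T=\tfrac{15}8b_0\varsigma,\qquad V=\mathcal V\big(t,\tfrac\varsigma5,y\big),\qquad X=\varphi\big(t,\tfrac\varsigma5,y\big)-\tfrac{11}{50}b_0\varsigma^2,$$

and we use the variables

$$\hat t=\frac{t'+b_0\varsigma}T,\qquad\hat z=\frac{x^1-X}{aT},\qquad\hat y=\frac yT,\qquad\hat u=\frac u\varsigma .$$

*The differential inequality.* We apply (4.5) with this choice of $V$ and $X$. Regarded as functions of $(t,u,y)$, the errors $E_1$ and $E_2$ are of class $C^1$ and $C^0$ respectively. Both vanish on $\{\mu>0\}$; for $E_2$, multiply the second equation in (2.5) by $\ell$. So $E_1=o(\varsigma)$ and $E_2=o(1)$ in the region under consideration.

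Passing from $t$ to $t'$ replaces the density $\sigma$ by $\sigma-\partial_i\mu(0)F^i$. We therefore put

$$\hat\sigma=\frac{\sigma-\partial_i\mu(0)F^i}a,\qquad\hat N=\frac{N+E_1\sigma}{a^2},\qquad G^i=\frac{F^i}a,\qquad w=\frac{|U-V|}a .$$

Since $|\sigma|\le Caw$, coerciveness and (4.5) give

$$\partial_{\hat t}\hat\sigma+\partial_{\hat z}\hat N+\operatorname{div}_{\hat y}G\ge-o(1)(1+w),\qquad\hat N\ge cw^2-o(1),\qquad|G|\le Cw .$$

*The values in the classical region.* We have $\mu/(b_0\varsigma)=\hat u+1-\frac{15}8\hat t+o(1)$. Integrating in $u$, we find that

$$\hat z=\frac23\Big(\frac{11}{50}+\int_{1/5}^{\hat u}\big(v+1-\tfrac{15}8\hat t\big)\,dv\Big)+o(1).$$

In particular,

$$\hat z=1-\hat t+o(1)\ \text{ at }\hat u=1,\qquad\hat z=\tfrac23\big(\hat u+\tfrac12\hat u^2\big)+o(1)\ \text{ at }\hat t=0 .$$

For $0\le\hat t\le1$ and $\hat u\ge1$, we have $\mu/(b_0\varsigma)\ge\frac18-o(1)$. So the strip in Lemma 4.4 lies in the classical region, and $\hat u=1+O(\epsilon)$ on it. The initial segment $0<\hat z<1+2\epsilon$ also lies in the classical region.

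On both sets, (2.6) gives $U-V=\varsigma(\frac15-\hat u)\,r+o(\varsigma)$. As $g^i(0)=0$, we have $F^i=o(\varsigma)$ there. With (4.4), this yields

$$\hat\sigma=\tfrac14-\tfrac54\hat u+o(1),\qquad\hat N=\tfrac12\hat\sigma^2+o(1).$$

Thus all hypotheses of Lemma 4.4 hold for small $\varsigma$, with $C_2$ independent of $\epsilon$. But

$$\int_0^1\hat\sigma_0\,d\hat z\to\int_0^1\big(\tfrac14-\tfrac54v\big)\cdot\tfrac23(1+v)\,dv=-\tfrac49>-\tfrac12 .$$

For small $\epsilon$, this contradicts (4.7). The last two claims follow from Lemmas 4.1 and 4.3. ∎

### 7.3. Stability

**Theorem 7.3 (Stable formation of discontinuities).** *Let $\mathcal U$ be coercive, let $0\ne\psi_0\in C_c^\infty(\mathbb R)$, and let $0<\delta<1$. For $\alpha>0$, consider the simple wave data and breaking time*

$$\bar U_0=\mathcal R\big(\lambda_*+\alpha\psi_0(x^1)\big),\qquad T_\alpha=\big(\alpha\max(-\psi_0')\big)^{-1}.$$

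*There is $c>0$ such that for each sufficiently small $\alpha$, there are a ball $B\subset\mathbb R^n$ and $\theta'>0$ with the following property. If $\|U_0-\bar U_0\|_{H^s(B)}\le\theta'$, then every entropy solution on $[0,(1+\delta)T_\alpha)\times\mathbb R^n$ with data $U_0$ and values in $\mathcal U$ satisfies $\operatorname{osc}U\ge c\alpha$ at some point with $t\ge(1-\delta)T_\alpha$.*

The data are unrestricted outside $B$. In particular, they may be constant outside a compact set.

*Proof.* Let $m_0=\max(-\psi_0')>0$. By Sard's theorem, $-\psi_0'$ has a regular value $m_1\in\big(m_0/(1+\delta),\,m_0\big)$. Let $x_0$ be the largest point at which $-\psi_0'=m_1$.

Then $-\psi_0'<m_1$ to the right of $x_0$, and $-\psi_0'>m_1$ on some interval $[x_0-d,x_0)$. We can therefore choose $T_1<1/m_1$ so close to $1/m_1$ that

$$\frac1d\int_{x_0-d}^{x_0}\big(\psi_0-\psi_0(x_0)\big)\,dx^1>\frac d{2T_1}.\tag{7.3}$$

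We place the front at $x_0$ and set

$$T=\frac{T_1}\alpha,\qquad a=\frac{\alpha d}{T_1},\qquad\lambda_0=\lambda_*+\alpha\psi_0(x_0),\qquad\psi(\hat x)=\frac{T_1}d\big(\psi_0(x_0+d\hat x)-\psi_0(x_0)\big)\quad(\hat x\ge0).$$

Then $\psi'\ge-T_1m_1>-1$. We extend $\psi$ to $\hat x<0$ by cutting off its derivative on a short interval.

For some $\kappa$ independent of $\alpha$, and for all small $\alpha$, conditions (5.2) hold. By (7.3), the data $\bar U_0$ satisfy (5.4) with room to spare, and they make the norm in (5.3) vanish. So if $B$ is large and $\theta'$ is small, then $U_0$ satisfies (5.3) and (5.4). Since $T<(1+\delta)T_\alpha$, Proposition 5.2 provides a jump of size at least $\theta a/2$.

Finally, we enlarge $B$ and decrease $\theta'$. By Cauchy stability and uniqueness in cones, $U$ is then classical up to time $(1-\delta)T_\alpha$ in the region used in Proposition 5.2. So the jump occurs later. ∎

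### 7.4. Acceleration waves

Let $V$ be a smooth solution on $[0,T]\times\mathbb R^n$ with values in a compact subset of $\mathcal O$. Let $\Gamma$ be a smooth function that is bounded below, put $\xi=-\nabla\Gamma$, and assume that

$$\partial_t\Gamma\ge\lambda(V,\xi)\qquad\text{on }\{\Gamma<0\}.$$

We regard $\{\Gamma<0\}$ as the region ahead of the front $\{\Gamma=0\}$. Let $x(t)$, $0\le t\le T$, be a curve on the front such that, in a neighborhood of it, $\partial_t\Gamma=\lambda(V,\xi)$ and $(V,\xi)$ is genuinely nonlinear. We assume that this curve is a ray, that is, an integral curve of $L=\partial_t+g^j\partial_j$. Note that $L\Gamma=0$ near the ray. We define

$$\nu=\ell\big(\partial_tr+\partial_j(A^jr)\big),$$

where all quantities are evaluated at $(V,\xi)$.

Substituting $U=V+\alpha\,\Gamma_+r+O(\Gamma_+^2)$ into (2.1) gives the classical amplitude equation $L\alpha+\nu\alpha=\alpha^2$. Its solution with initial value $\alpha_0>0$ blows up before time $T$ exactly when

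$$\alpha_0\int_0^T\exp\Big(-\int_0^t\nu\big(t',x(t')\big)\,dt'\Big)\,dt>1 .\tag{7.4}$$

**Theorem 7.4 (Acceleration waves become discontinuous).** *Assume (7.4). Suppose that $U_0=V(0)$ on $\{\Gamma(0,\cdot)<0\}$, and that near $x(0)$, on the side $\Gamma>0$,*

$$|U_0-V|\le C\Gamma,\qquad\ell(U_0-V)\ge\alpha_0\Gamma .$$

*Then every entropy solution on $[0,T)\times\mathbb R^n$ with data $U_0$ satisfies $\operatorname{osc}U>0$ at some point of $\{\Gamma\le0\}$.*

*Proof.* Suppose not. Since (7.4) is an open condition, we may decrease $T$ and assume that $\operatorname{osc}U=0$ on $\{\Gamma\le0\}$ for $0\le t\le T$. Proposition 3.2, applied to $\Gamma+P_R$ with $R\to\infty$, shows that $W=U-V$ vanishes on $\{\Gamma<0\}$. By compactness, the essential supremum $m(d)$ of $|W|$ over $\{0<\Gamma<d\}$ near the ray tends to zero with $d$.

*The test function.* Let $b$ be the square of a smooth function that is supported in a thin tube of rays about $x(t)$, does not vanish on $x(t)$, and is chosen so that

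$$Lb+(\operatorname{div}g-\nu)\,b=0 .$$

Then $|\partial b|\le C\sqrt b$. Differentiating $\ell r=1$ and $\ell A^jr=g^j$, we find that

$$\big(\partial_t(b\ell)+\partial_j(b\ell)A^j\big)\,r=0 .\tag{7.5}$$

We set

$$\mathcal B(t)=\int_{\{\Gamma(t,\cdot)=0\}}b\,\frac{dS}{|\nabla\Gamma|}.$$

The flow of $L$ preserves $\Gamma$ and multiplies the measure $b\,dx$ by $\exp(\int\nu)$. Hence $\mathcal B(t)/\mathcal B(0)$ is an average of $\exp(\int_0^t\nu)$ over the rays in the tube. We fix the tube so thin that, by (7.4),

$$\alpha_0\,\mathcal B(0)\int_0^T\frac{dt}{\mathcal B(t)}>1 .\tag{7.6}$$

With $h$ as in (4.6), we let

$$\vartheta(t)=\frac{\int_t^T\mathcal B^{-1}}{\int_0^T\mathcal B^{-1}},\qquad\zeta=b\,h\big(\vartheta(t)-\Gamma/d\big).$$

On the support of $W$, the function $\zeta$ vanishes outside $\{0\le\Gamma\le d\,\vartheta(t)\}$, and this layer collapses at $t=T$.

*The inequality.* We test the equation $\partial_tW+\partial_j\big(A^j(V)W+f^j(U|V)\big)=0$ with $\zeta\ell$. We then subtract $K$ times (2.4), tested with $\zeta$. Using the eikonal equation and (7.5), we obtain

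$$\int\zeta\sigma\big|_{t=0}\,dx+\iint bh'\Big(\vartheta'\sigma+\frac Nd\Big)\le C\iint h\sqrt b\,\big(|W'|+K|W|^2\big),\tag{7.7}$$

where $\sigma=\ell W-Ke$, where $N$ is given by (4.2), and where $K\ge1$. The constant $C$ does not depend on $d$, $K$ or $\epsilon$.

Take $K$ large depending on $\epsilon$, and then $d$ small, so that (4.3) applies. Since $\vartheta'<0$, we have $\vartheta'\sigma\ge\vartheta'\ell W$. Completing the square gives

$$\vartheta'\sigma+\frac Nd\ge-\frac{d\,\vartheta'^2}{2(1-2\epsilon)}+\frac1d\Big(\frac\epsilon2(\ell W)^2+cK|W'|^2\Big).$$

In the layer, we have $h'\ge\epsilon$, $h\le2$ and $|W|\le m(d)$. By Young's inequality, the last term absorbs the right side of (7.7), up to a pointwise error

$$Cd\Big(\frac1{\epsilon K}+\frac{K^2m(d)^2}{\epsilon^2}\Big).$$

The layer has volume $O(d)$. By the coarea formula and the assumptions on the data, as $d\to0$,

$$\int bh'\,dx\le d\,(1+\epsilon)\big(\mathcal B(t)+o(1)\big),\qquad\int\zeta\sigma\big|_{t=0}\,dx\ge d^2\big(\tfrac12\alpha_0\mathcal B(0)-C\epsilon-o(1)\big).$$

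We divide (7.7) by $d^2$. We let $d\to0$, then $K\to\infty$, and then $\epsilon\to0$. This yields

$$\alpha_0\,\mathcal B(0)\le\int_0^T\mathcal B\,\vartheta'^2\,dt=\Big(\int_0^T\frac{dt}{\mathcal B(t)}\Big)^{-1},$$

which contradicts (7.6). ∎
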